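\documentclass[11pt, a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bE}{\mathbb{E}}
\DeclareMathOperator{\bP}{\mathbb{P}}
\newcommand\bR{{\mathbb{R}}}
\newcommand\bZ{{\mathbb{Z}}}
\newcommand\eps{\varepsilon}
\newcommand\e{{\mathrm{e}}}
\newcommand\op{{\mathrm{op}}}
\newcommand\cA{{\mathcal{A}}}
\newcommand\cB{{\mathcal{B}}}
\newcommand\cD{{\mathcal{D}}}
\newcommand\cE{{\mathcal{E}}}
\newcommand\cH{{\mathcal{H}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\cL{{\mathcal{L}}}
\newcommand\cO{{\mathcal{O}}}
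\newcommand\cX{{\mathcal{X}}}

\title{Nearly optimal rates in homogenization and in the iterated
almost sure invariance principle for quickly mixing dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For quickly mixing dynamical systems, we approximate the iterated Birkhoff sums of
each order $r$ by iterated integrals of a Brownian motion, with almost sure error
$O(n^{(r-1)/2}(\log n)^\alpha)$. We also prove that a slow variable of any dimension,
driven by such a system with steps of size $\eps$, stays within
$O(\eps|\log\eps|^\alpha)$ of its limiting diffusion, which may be degenerate.
Both rates are optimal up to the logarithm. The results hold for Young towers with
exponential or stretched exponential tails, and for exponentially mixing, volume
preserving, partially hyperbolic diffeomorphisms with polynomial growth in the centre.
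\end{abstract}

\section{Introduction and main results}

Let $f\colon X\to X$ be a measurable map of a bounded, complete and separable metric
space, with an invariant Borel probability measure $\mu$. We pick $y$ at random
according to $\mu$ and write $y_k=f^k(y)$. When $f$ is chaotic, the sequence $(y_k)$
acts on slower variables as white noise would. The standard model is the fast-slow system
\begin{equation}\label{eq:fs}
  x_{k+1}=x_k+\eps\, b(x_k,y_k)+\eps^2 a(x_k,y_k)\,,
  \qquad \int b(x,y)\,d\mu(y)=0\,,
\end{equation}
with a fixed $x_0\in\bR^d$. As $\eps\to0$, the path $t\mapsto x_{\lfloor t/\eps^2\rfloor}$
often converges in law to a diffusion. This is called deterministic homogenization.
We ask how large the distance between the path and the diffusion is.

If $a=0$ and $b(x,y)=\varphi(y)$, this is a question about Birkhoff sums. Let
$\varphi\colon X\to\bR^d$ be H\"older continuous with mean zero, and put
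$\varphi_k=\varphi(y_k)$.

\begin{defn}
The observable $\varphi$ satisfies the \emph{almost sure invariance principle} (ASIP)
with rate $O(r_n)$ if some extension of $(X,\mu)$ carries a Brownian motion $W$ with
\[
  \varphi_0+\cdots+\varphi_{n-1}=W_n+O(r_n)\quad\text{almost surely.}
\]
\end{defn}

For independent and identically distributed (iid) summands with an exponential moment,
the best rate is $O(\log n)$. This is due to Koml\'os, Major and Tusn\'ady~\cite{KMT}
for $d=1$ and to Zaitsev~\cite{Z98} in general. For hyperbolic dynamical systems, the
vector valued ASIP was proved by Melbourne and Nicol~\cite{MN09}, and
Gou\"ezel~\cite{G10} obtained the rate $O(n^{1/4+\delta})$ for all $\delta>0$.
Smaller powers of $n$ became accessible with the work of Berkes, Liu and
Wu~\cite{BLW14} on functions of iid sequences, which was extended to vectors
in~\cite{KW20} and brought to dynamics by Korepanov~\cite{K18}. Cuny, Dedecker,
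Korepanov and Merlev\`ede then reached a power of the logarithm:

\begin{thm}[\cite{CDKM}]\label{thm:CDKM}
If $f$ is nonuniformly expanding and its return time has tails
$O(\e^{-\kappa n^\gamma})$, where $\kappa>0$ and $0<\gamma\le1$, then real valued
H\"older observables with mean zero satisfy the ASIP with rate $O((\log n)^{1+1/\gamma})$.
\end{thm}

When $d\ge2$, a uniform approximation of Birkhoff sums does not control the solution
of~\eqref{eq:fs}, however good its rate. The solution also depends on the
\emph{iterated sums}
\[
  S^{(r)}_{k,l}=\sum_{k\le k_1<\cdots<k_r<l}\varphi_{k_1}\otimes\cdots\otimes\varphi_{k_r}\,.
\]
To describe their Brownian counterparts, set
\begin{equation}\label{eq:Sigma}
  \Gamma=\sum_{k\ge1}\bE(\varphi_0\otimes\varphi_k)\,,\qquad
  \Sigma=\bE(\varphi_0\otimes\varphi_0)+\Gamma+\Gamma^{T}\,.
\end{equation}
Given a Brownian motion $W$ with covariance $\Sigma$, let $W^{(0)}_{s,t}=1$,
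$W^{(1)}_{s,t}=W_t-W_s$ and, using It\^o integrals,
\[
  W^{(r)}_{s,t}=\int_s^t W^{(r-1)}_{s,u}\otimes dW_u+\int_s^t W^{(r-2)}_{s,u}\otimes\Gamma\,du\,,
  \qquad r\ge2\,.
\]
For the system~\eqref{eq:fs}, let $\Sigma(x)$ be the matrix~\eqref{eq:Sigma} of the
observable $b(x,\cdot)$. The limiting diffusion starts at $x_0$ and solves
\begin{equation}\label{eq:SDE}
  d\cX_t=\bar a(\cX_t)\,dt+\Sigma(\cX_t)^{1/2}\,dB_t\,,\qquad
  \bar a(x)=\bE a(x,y_0)+\sum_{k\ge1}\bE\bigl(D_xb(x,y_k)\,b(x,y_0)\bigr)\,,
\end{equation}
where $B$ is a standard Brownian motion.

Convergence in law was proved by Dolgopyat~\cite{D04} for a class of partially hyperbolic
maps. For Young towers it was proved, by way of iterated sums and rough paths, by Kelly
and Melbourne~\cite{KM16,KM17} and by Chevyrev, Friz, Korepanov, Melbourne and
Zhang~\cite{CFKMZ}. Much less is known about rates. When $d=1$ and
$b(x,y)=h(x)\varphi(y)$, iterated sums can be avoided, and rates $\eps^\delta$ with
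$\delta\le1/2$ were obtained by Antoniou and Melbourne~\cite{AM19} and by Liu and
Wang~\cite{LW24}; see~\cite{FV25} for vector valued Birkhoff sums. In higher dimension,
the closest earlier results are due to Friz and Kifer~\cite{FK24} and
Kifer~\cite{Ki25}. Under uniform mixing conditions they obtain, for some $\delta>0$,
the error $O(\eps^\delta)$ for equations of product form and the error
$O(n^{r/2-\delta})$ for $S^{(r)}_{0,n}$.

\medskip

We determine the correct powers of $n$ and $\eps$. Let us call $(f,\mu)$
\emph{quickly mixing} if it is of one of the following types, which are defined in
Subsection~\ref{sec:maps}:
\begin{itemize}
  \item[(Y)] mixing nonuniformly expanding or hyperbolic maps whose return times have
    tails $O(\e^{-\kappa n^\gamma})$, such as the doubling and Gauss maps,
    Collet-Eckmann and Alves-Viana maps, dispersing billiards and H\'enon attractors;
  \item[(P)] exponentially mixing, volume preserving diffeomorphisms with polynomial
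    growth in the centre, such as ergodic automorphisms of tori and
    nilmanifolds~\cite{GS14} and time-one maps of smooth contact Anosov
    flows~\cite{L04}. For this type we set $\gamma=1$.
\end{itemize}
Our main results are:

\begin{thm}\label{thm:iter}
Let $(f,\mu)$ be quickly mixing and let $\varphi\colon X\to\bR^d$ be H\"older continuous
with mean zero. Some extension of $(X,\mu)$ carries a Brownian motion $W$ with
covariance $\Sigma$ such that, for every $r\ge1$,
\begin{equation}\label{eq:iter}
  \max_{0\le k<l\le n}\frac{\bigl|S^{(r)}_{k,l}-W^{(r)}_{k,l}\bigr|}{(l-k)^{(r-1)/2}}
  =O\bigl((\log n)^{\alpha}\bigr)\quad\text{almost surely,}
\end{equation}
where $\alpha$ depends only on $r$ and $\gamma$.
\end{thm}

\begin{thm}\label{thm:hom}
Let $(f,\mu)$ be quickly mixing and let $s>d/2+3$ be an integer. Suppose that
in~\eqref{eq:fs} the maps $y\mapsto a(\cdot,y)$ and $y\mapsto b(\cdot,y)$ are H\"older
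continuous from $X$ to $C^s_b(\bR^d,\bR^d)$. For each $0<\eps<1/2$, the solutions
of~\eqref{eq:fs} and~\eqref{eq:SDE} can be coupled so that, for all $1\le p<\infty$,
\[
  \Bigl\|\sup_{0\le t\le1}\bigl|x_{\lfloor t/\eps^2\rfloor}-\cX_t\bigr|\Bigr\|_p
  \le C_p\,\eps\,|\log\eps|^{\alpha}\,.
\]
Here $C_p$ does not depend on $\eps$, and $\alpha$ depends only on $d$ and $\gamma$.
\end{thm}

\begin{rmk}
Theorem~\ref{thm:hom} requires no product form, commutativity or ellipticity.
Equation~\eqref{eq:SDE} is well posed because a nonnegative matrix function of class
$C^2_b$ has a Lipschitz square root. The proof is unchanged if a term bounded by
$C\eps^3$ is added to~\eqref{eq:fs}. By sampling at integer times, it therefore covers
smooth differential equations driven by a flow whose time-one map is of type~(P).
\end{rmk}

\begin{rmk}
The power of $\eps$ is optimal. If $\Sigma(x_0)\ne0$, then $(\cX_{\eps^2}-x_0)/\eps$
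converges in law to a nonzero Gaussian vector, while $(x_1-x_0)/\eps$ is bounded. So
every coupling has error at least $c\eps$.

The powers in Theorem~\ref{thm:iter} are optimal too. Let $d=1$ and $\Sigma>0$, and
suppose that the errors in $S^{(r-1)}_{0,n}$ and $S^{(r)}_{0,n}$ were both
$O(n^{(r-1)/2})$. Comparing times $n$ and $n+1$ would give
$W^{(r-1)}_{0,n}(W_{n+1}-W_n-\varphi_n)=O(n^{(r-1)/2})$. This is false, because
$\varphi$ is bounded, $|W^{(r-1)}_{0,n}|\ge n^{(r-1)/2}$ infinitely often, and
$W_{n+1}-W_n$ is unbounded along these $n$.
\end{rmk}

\begin{rmk}
We do not find the best power of the logarithm. For $d=r=1$ and nonuniformly expanding
maps, our $\alpha$ is larger than that of Theorem~\ref{thm:CDKM}, and we do not address
the rate $O(\log n)$ conjectured in~\cite{CDKM}. On the other hand, maps of type~(P) are
not assumed to have a Young tower. For them the case $r=1$ may be compared with the
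rates of order $n^{1/4}$, up to logarithms, obtained for toral automorphisms
in~\cite{DMP14}.
\end{rmk}

In Section~\ref{sec:red} we state our assumptions and approximate orbits by local
functions of an iid sequence. Section~\ref{sec:coupling} contains the main construction.
We reveal all the iid variables simultaneously, in an auxiliary continuous time, so that
the sums over dyadic intervals form one continuous martingale. We couple it with a
Gaussian martingale by comparing square roots of covariances, an idea of Eldan,
Mikulincer and Zhai~\cite{EMZ20} for the central limit theorem. The point here is that the
square roots are close in operator norm, whatever the dimension. This allows us to
integrate a whole Gaussian path against the coupling error, which is what double sums
require. (Other couplings of iterated integrals, designed for numerical schemes, appear
in~\cite{Da14,FL15}.) Theorems~\ref{thm:iter} and~\ref{thm:hom} are proved in
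Sections~\ref{sec:iter} and~\ref{sec:hom}. Two proofs are left to the appendices.

\medskip

We write $A\ll B$ for $A\le CB$, and $A\lesssim B$ for $A\le C(\log n)^\alpha B$. The
constants $C$ and $\alpha$ may change from line to line, but do not depend on $n$, on
time indices or on test vectors. The norm of $L^q$ is $\|\cdot\|_q$, and the operator
norm is $|\cdot|_\op$. Couplings with a common marginal are always glued so as to be
conditionally independent given that marginal.

\section{Reduction to a two-block factor}\label{sec:red}

\subsection{Quickly mixing maps}\label{sec:maps}

A system is of type~(Y) if $f$ is nonuniformly expanding as in~\cite[Sec.~2.1]{CDKM} or
nonuniformly hyperbolic as in~\cite{Y98,CDKM23}, its physical measure $\mu$ is mixing,
and the reference measure of the set where the return time exceeds $n$ is
$O(\e^{-\kappa n^\gamma})$, with $\kappa>0$ and $0<\gamma\le1$. We use these assumptions
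only through the facts recalled in Subsection~\ref{sec:MC}.

A system is of type~(P) if $X$ is a closed Riemannian manifold, $\mu$ is its normalized
volume, $f$ is a $C^2$ diffeomorphism, and for some $C,c>0$ and all $k\ge1$:
\begin{itemize}
  \item $|\Cov(\phi,\psi\circ f^k)|\le C\e^{-ck}\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}$
    for Lipschitz $\phi,\psi\colon X\to\bR$;
  \item $|Df^k|_{E^-}|_\op+|Df^{-k}|_{E^+}|_\op\le Ck^C$ for a continuous invariant
    splitting $TX=E^+\oplus E^-$.
\end{itemize}

\subsection{Markov shift}\label{sec:MC}

Let $(\epsilon_k)_{k\in\bZ}$ be iid in a countable set $\cA$, and let
$h\colon\cA\to\{1,2,\ldots\}$ satisfy $\bP(h(\epsilon_0)\ge n)\ll\e^{-cn^\gamma}$.
Consider the stationary Markov chain $g=(g_k)_{k\in\bZ}$ which moves from $g_k=(w,i)$
to $(w,i+1)$ if $i<h(w)-1$, and to $(\epsilon_{k+1},0)$ otherwise. The states $(w,0)$
form its \emph{base}. Let $s^+_\ell$ and $s^-_\ell$ count the visits to the base during
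$[0,\ell]$ and $[-\ell,0]$.

Every system of type~(Y) is a factor of the shift on such a chain. That is, there is a
measurable map $\pi$, defined almost everywhere, which intertwines the shift with $f$
and for which $\pi(g)$ has law $\mu$. Moreover, for some $\theta\in(0,1)$,
\begin{equation}\label{eq:pi}
  \dist(\pi(g),\pi(g'))\ll\theta^{s^+_\ell}+\theta^{s^-_\ell}
  \qquad\text{if $g_k=g'_k$ for all $|k|\le\ell$}\,.
\end{equation}
See~\cite[Thm.~3.4]{K18} and~\cite{CDKM18} for expanding maps. For hyperbolic maps one
takes the two-sided version of the chain of the quotient map~\cite{CDKM23}.

Suppose that the chain is aperiodic. Let $T$ be the first time at which $g$ meets a copy
that has an independent stationary state at time $0$ and uses the same $\epsilon_k$
afterwards. By~\cite[Lemma~2.1 and Appendix~B]{CDKM}, there is $c>0$ with
\begin{equation}\label{eq:meet}
  \bP(T\ge\ell)+\bE\bigl(\theta^{s^{\pm}_\ell}\bigr)\ll\e^{-c\ell^\gamma}\,.
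\end{equation}

\subsection{Two-block factors}

We call $(y'_k)_{k\ge0}$ a \emph{two-block factor with block length $m$} if
\[
  (y'_{jm},\ldots,y'_{jm+m-1})=G(\xi_j,\xi_{j+1})\,,\qquad j\ge0\,,
\]
where $G$ is measurable and the $\xi_j$ are iid in a standard Borel space. Then
$(y'_k)_{k\le i}$ and $(y'_k)_{k\ge i+2m}$ are independent for every $i$.
The next proposition is the only property of $(f,\mu)$ that is used later.

\begin{prop}\label{prop:block}
Let $(f,\mu)$ be quickly mixing. For every $N\ge2$, the orbit $(y_k)$ can be coupled with
an $X$-valued two-block factor with block length $m\ll(\log N)^{1/\gamma}$ so that
\[
  \bE\dist(y_k,y'_k)\le1/N\qquad\text{for }0\le k<N\,.
\]
\end{prop}

\begin{proof}
Type~(P) is treated in Appendix~\ref{sec:P}. Consider type~(Y), first with an aperiodic
chain. Given $k$ and $\ell$, start a second chain at time $k-2\ell$ from a fixed state of
positive stationary probability, and run it with the same $\epsilon_i$.
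By~\eqref{eq:meet}, it agrees with $g$ on $[k-\ell,k+\ell]$ outside an event of probability
$O(\e^{-c\ell^\gamma})$. Centre this segment of the second chain at time $0$, extend it
by a fixed rule to a trajectory in the domain of $\pi$, and let $y'_k$ be the image.
By~\eqref{eq:pi} and~\eqref{eq:meet}, $\bE\dist(y_k,y'_k)\ll\e^{-c\ell^\gamma}$.
Now $y'_k$ is a fixed function of $\epsilon_{k-2\ell+1},\ldots,\epsilon_{k+\ell}$, so
$(y'_k)$ is a two-block factor with $m=3\ell$. Take $\ell=\lceil C(\log N)^{1/\gamma}\rceil$
with $C$ large.

If the period is $P>1$, condition the chain to visit its base only at multiples of $P$.
The law of $\pi(g)$ becomes an $f^P$-invariant measure which is absolutely continuous with
respect to $\mu$. It is still $\mu$, because $f$ is mixing. The conditioned chain is the
aperiodic chain with heights $h/P$, slowed down by the factor $P$. The construction above
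applies to that chain, producing $P$ consecutive points at a time.
\end{proof}

From now on, $H$ is a separable real Hilbert space and $\varphi\colon X\to H$ is H\"older
continuous with exponent $\eta\in(0,1]$, norm $\|\varphi\|_{C^\eta}$ and mean zero. We keep
the notation of the introduction.

\begin{lemma}\label{lem:cov}
The trace norm of $\bE(\varphi_0\otimes\varphi_k)$ is at most
$C\e^{-ck^\gamma}\|\varphi\|_{C^\eta}^2$, where $C,c>0$ depend only on $(f,\mu)$ and $\eta$.
\end{lemma}

\begin{proof}
For large $k$, apply Proposition~\ref{prop:block} with $N=\lfloor\exp(c'k^\gamma)\rfloor$,
where $c'$ is so small that $2m\le k$. Then $y'_0$ and $y'_k$ are independent, and
$\bE|\varphi(y_i)-\varphi(y'_i)|\le\|\varphi\|_{C^\eta}N^{-\eta}$ for $i=0,k$.
\end{proof}

Thus $\Gamma$ and $\Sigma$ are of trace class, and $\Sigma=\lim n^{-1}\Cov(S^{(1)}_{0,n})$
is nonnegative.

\section{Coupling of simple and double sums}\label{sec:coupling}

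Both main theorems follow from the next result. The Hilbert space is needed for
Theorem~\ref{thm:hom}, where $\varphi(y)$ will be the vector field $b(\cdot,y)$.

\begin{thm}\label{thm:coupling}
Let $n\ge8$ and $p=\log n$. The orbit $(y_k)$ can be coupled with an $H$-valued Brownian
motion $W$ with covariance $\Sigma$ so that, for all unit vectors $u,v\in H$ and all
$0\le k<l\le n$,
\[
  \bigl\|\langle u,S^{(1)}_{k,l}-W^{(1)}_{k,l}\rangle\bigr\|_p\lesssim1
  \qquad\text{and}\qquad
  \bigl\|\langle u\otimes v,S^{(2)}_{k,l}-W^{(2)}_{k,l}\rangle\bigr\|_p\lesssim\sqrt{l-k}\,.
\]
The power of $\log n$ depends only on $\gamma$.
\end{thm}

We may assume that $n$ is a large power of $2$ and that $|\varphi|\le1$. Write
$z^u=\langle u,z\rangle$, and $z_I=\sum_{j\in I}z_j$ for a sequence $(z_j)$ and an integer
interval $I$. In this section $q=Ap$, where $A\ge1$ is an arbitrary fixed number. Each
estimate in $L^q$ is claimed for every such $A$, so H\"older's inequality can be used freely.

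We need two classical inequalities. If $M$ is a real continuous martingale starting at $0$,
with quadratic variation $[M]$, then
$\|\sup_t|M_t|\|_q\ll\sqrt q\,\|[M]_\infty^{1/2}\|_q$ (the Burkholder-Davis-Gundy, or BDG,
inequality). If real random variables $\zeta_j$ are independent along each residue class
modulo $3$, then by the Marcinkiewicz-Zygmund inequality
\begin{equation}\label{eq:MZ}
  \|\zeta_I-\bE\zeta_I\|_q\ll\sqrt{q|I|}\,\max_j\|\zeta_j\|_q\,.
\end{equation}

\subsection{Step 1. (\textit{Finite approximation})}

Apply Proposition~\ref{prop:block} with $N=\lceil n^{10p/\eta}\rceil$. Then $m\lesssim1$ and
$\|\varphi_k-\varphi(y'_k)\|_p\ll N^{-\eta/p}\le n^{-10}$ for $k<N$. Choose a fine finite
partition of the space of the $\xi_j$. Replace $\varphi(y'_k)$ by its conditional expectation
given the atoms that contain the $\xi_j$, project it on a large finite dimensional subspace
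$H_0$, and subtract the mean. This gives a two-block factor $(\psi_k)$ with values in $H_0$,
such that
\begin{equation}\label{eq:psi}
  |\psi_k|\le2\,,\qquad\bE\psi_k=0\,,\qquad\|\varphi_k-\psi_k\|_p\ll n^{-10}\quad\text{for }k<N\,.
\end{equation}
Its iid variables, still denoted by $\xi_j$, take values in a finite set $\cE$. No constant
below depends on $\#\cE$ or on $\dim H_0$. The block sums have the form
\[
  U_j=\sum_{k=jm}^{jm+m-1}\psi_k=F(\xi_j,\xi_{j+1})\,,\qquad|F|\le2m\,.
\]

\subsection{Step 2. (\textit{Martingale embedding})}

Let $(\nu^j_t)_{t\ge0}$, $j\in\bZ$, be independent Wright-Fisher diffusions on the probability
measures on $\cE$, started at the law of $\xi_0$; see~\cite[Ch.~10]{EK86}. Each is a continuous
martingale with
\[
  d[\nu(w),\nu(w')]_t=\nu_t(w)\bigl(\mathbf 1_{w=w'}-\nu_t(w')\bigr)\,dt\,.
\]
Put $\theta^j_t=1-\sum_w\nu^j_t(w)^2\in[0,1]$. By It\^o's formula,
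$\frac{d}{dt}\bE\theta^j_t=-\bE\theta^j_t$. Hence
\begin{equation}\label{eq:theta}
  \|\theta^j_t\|_q\le\e^{-t/q}\qquad\text{and}\qquad
  \Bigl\|\int_0^\infty\theta^j_t\,dt\Bigr\|_q\le q\,.
\end{equation}
So $\nu^j_t$ converges to a point mass. Its location has the law of $\xi_0$ by the martingale
property, and we identify it with $\xi_j$.

Extend $F$ bilinearly to measures. Let $h_{j,t}(w)=F(\nu^{j-1}_t,w)+F(w,\nu^{j+1}_t)$ and define
\[
  Y_j(t)=\sum_w\int_0^t h_{j,s}(w)\,d\nu^j_s(w)\,,\qquad
  \chi_j=\sum_w\int_0^\infty F(\nu^{j-1}_s,w)\,d\nu^j_s(w)\,.
\]
The process $F(\nu^j_t,\nu^{j+1}_t)$ runs from $\bE U_j=0$ to $U_j$, and its two arguments have
zero covariation. Writing $Y_j=Y_j(\infty)$, we get from the product rule
\begin{equation}\label{eq:cob}
  U_j=Y_j+\chi_{j+1}-\chi_j\,.
\end{equation}

The sequence $(Y_j(\cdot),\chi_j)$ is stationary. The martingale $Y_j(\cdot)$ is a function of
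$\nu^{j-1},\nu^j,\nu^{j+1}$, and $\chi_j$ is a function of $\nu^{j-1},\nu^j$. Distinct
$Y_j(\cdot)$ have zero covariation. The quadratic variation of $Y_j(\cdot)$ has the matrix valued
density
\[
  C_j(t)=\frac12\sum_{w\ne w'}\nu^j_t(w)\nu^j_t(w')\bigl(h_{j,t}(w)-h_{j,t}(w')\bigr)^{\otimes2}\,,
  \qquad\tr C_j(t)\le32m^2\theta^j_t\,.
\]
The same bound holds for the integral defining $\chi_j$. By~\eqref{eq:theta} and BDG,
\begin{equation}\label{eq:Ymom}
  \bigl\|[Y^u_j]_\infty\bigr\|_q+\|Y^u_j\|_q+\|\chi^u_j\|_q\lesssim1\,.
\end{equation}

\subsection{Step 3. (\textit{Gaussian approximation})}

The following lemma is proved in Appendix~\ref{sec:sqrt}.

\begin{lemma}\label{lem:sqrt}
Let $A_0,\ldots,A_{n-1}$ be random nonnegative symmetric matrices with $\tr A_j\le R$, which are
independent along each residue class modulo $3$. Let $\hat Q=\sum_jA_j$ and $Q=\bE\hat Q$.
Then for $q\ge\log n\ge2$,
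\[
  \bigl\|\,|\hat Q^{1/2}-Q^{1/2}|_\op\bigr\|_q\le Cq^2\sqrt R\,,
\]
where $C$ is an absolute constant.
\end{lemma}

Let $\cD$ be the set of dyadic subintervals of $[0,n)\cap\bZ$, singletons included. Consider the
martingale $M(t)=(Y_I(t))_{I\in\cD}$ in the Euclidean space $H_0^\cD$. Its quadratic variation
has density
\[
  \hat Q_t=\sum_{j=0}^{n-1}T_jC_j(t)T_j^*\,,\qquad\text{where }\
  T_jz=(\mathbf 1_{j\in I}\,z)_{I\in\cD}\,.
\]
Each $j$ lies in $1+\log_2n$ intervals, so the $j$th summand has trace $\lesssim\theta^j_t\le1$.
Put $Q_t=\bE\hat Q_t$ and $\delta_t=|\hat Q_t^{1/2}-Q_t^{1/2}|_\op$. By Lemma~\ref{lem:sqrt},
$\|\delta_t^2\|_q\lesssim1$ uniformly in $t$. Also $\delta_t^2\le\tr\hat Q_t+\tr Q_t$, so
$\|\delta_t^2\|_q\lesssim n\e^{-t/q}$. Using the first bound for $t\le q^2$ and the second for
$t>q^2$, we obtain
\begin{equation}\label{eq:delta}
  \Bigl\|\int_0^\infty\delta_t^2\,dt\Bigr\|_q\lesssim1\,.
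\end{equation}

Let $B'$ be an independent standard Brownian motion in $H_0^\cD$, and set
$dB=\hat Q_t^{-1/2}dM+\Pi_t\,dB'$. Here $\Pi_t$ is the orthogonal projection on $\ker\hat Q_t$,
and $\hat Q_t^{-1/2}$ is taken to be zero on this kernel. By L\'evy's theorem, $B$ is a standard
Brownian motion, and $dM=\hat Q_t^{1/2}dB$. Define
\[
  (Z_I(t))_{I\in\cD}=\int_0^tQ_s^{1/2}\,dB_s\,,\qquad Z_j(t)=Z_{\{j\}}(t)\,.
\]
The matrix $Q_s=\sum_jT_j(\bE C_0(s))T_j^*$ is deterministic. Therefore the $Z_j(\cdot)$ are
independent Gaussian martingales, and $Z_I(t)=\sum_{j\in I}Z_j(t)$ almost surely, in agreement
with our notation. The vectors $Z_j=Z_j(\infty)$ are iid, with covariance $\Sigma_U=\Cov(Y_0)$.
By~\eqref{eq:Ymom} and Doob's inequality,
\begin{equation}\label{eq:Zmom}
  \bigl\|\sup_t|Z^u_I(t)|\bigr\|_q\lesssim\sqrt{|I|}\,.
\end{equation}

Let $D_j(t)=Y_j(t)-Z_j(t)$. The vector $(D_I)_{I\in\cD}$ has differential
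$(\hat Q_t^{1/2}-Q_t^{1/2})\,dB$. So for all continuous adapted real processes $c_I$,
\begin{equation}\label{eq:key}
  \Bigl[\sum_{I\in\cD}\int_0^\cdot c_I\,dD^v_I\Bigr]_\infty
  \le\Bigl(\sum_{I\in\cD}\sup_tc_I(t)^2\Bigr)\int_0^\infty\delta_t^2\,dt\,.
\end{equation}
Every interval $K\subset[0,n)$ is a disjoint union of $O(\log n)$ dyadic intervals. Thus
\eqref{eq:delta}, \eqref{eq:key} and BDG give
\begin{equation}\label{eq:level1}
  \bigl\|\sup_t|D^u_K(t)|\bigr\|_q\lesssim1\,,\qquad\text{and then}\qquad
  \|U^u_K-Z^u_K\|_q\lesssim1
\end{equation}
by~\eqref{eq:cob} and~\eqref{eq:Ymom}.

\subsection{Step 4. (\textit{Double sums})}

In this step, $\sum_{i<j}$ runs over the pairs $i<j$ in an interval $K\subset[0,n)$.

\begin{lemma}\label{lem:double}
$\displaystyle\Bigl\|\sum_{i<j}\bigl(U^u_iU^v_j-\bE(U^u_iU^v_j)-Z^u_iZ^v_j\bigr)\Bigr\|_q\lesssim\sqrt{|K|}$.
\end{lemma}

\begin{proof}
We first show that
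\begin{equation}\label{eq:YZ}
  \Bigl\|\sum_{i<j}\bigl(Y^u_iY^v_j-Z^u_iZ^v_j\bigr)\Bigr\|_q\lesssim\sqrt{|K|}\,.
\end{equation}
Let $K$ be dyadic. For $i\ne j$ we have $[Y^u_i,Y^v_j]=[Z^u_i,Z^v_j]=0$. By the product rule, the
sum in~\eqref{eq:YZ} equals
\begin{equation}\label{eq:two}
  \sum_{i<j}\int_0^\infty D^u_i\,dY^v_j+\sum_{i<j}\int_0^\infty Z^u_i\,dD^v_j\,,
\end{equation}
plus two terms in which the integrands carry $(j,v)$ and the integrators carry $(i,u)$. Those two
are estimated in the same way, with left and right exchanged.

Since distinct $Y_j$ have zero covariation, the first martingale in~\eqref{eq:two} has total
quadratic variation at most
\[
  \sum_{j\in K}\sup_t\bigl|D^u_{K\cap[0,j)}(t)\bigr|^2\,[Y^v_j]_\infty\,.
\]
By~\eqref{eq:Ymom} and~\eqref{eq:level1}, this is $\lesssim|K|$ in $L^q$.

For the second one, let $I^-$ and $I^+$ be the left and right halves of a dyadic interval $I$.
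Each pair $i<j$ lies in exactly one set $I^-\times I^+$. Hence the second term equals
\[
  \sum_{I\in\cD,\ I\subset K,\ |I|\ge2}\ \int_0^\infty Z^u_{I^-}\,dD^v_{I^+}\,.
\]
The intervals $I^+$ are distinct. By~\eqref{eq:key}, \eqref{eq:delta} and~\eqref{eq:Zmom}, the
quadratic variation has $L^q$ norm $\lesssim\sum_{I\subset K}|I|\lesssim|K|$. Now BDG
gives~\eqref{eq:YZ} for dyadic $K$.

A general $K$ splits into $O(\log n)$ dyadic intervals. Two of them, $I<I'$, contribute the cross term
\[
  Y^u_IY^v_{I'}-Z^u_IZ^v_{I'}=D^u_IZ^v_{I'}+Z^u_ID^v_{I'}+D^u_ID^v_{I'}\,,
\]
evaluated at $t=\infty$. It is $\lesssim\sqrt{|K|}$ in $L^q$ by~\eqref{eq:Zmom}
and~\eqref{eq:level1}. This proves~\eqref{eq:YZ}.

Finally, let $K=[k,l)$. By~\eqref{eq:cob} and telescoping,
\[
  \sum_{i<j}\bigl(U^u_iU^v_j-Y^u_iY^v_j\bigr)
  =\sum_{j\in K}\bigl(\chi^u_jU^v_j-Y^u_j\chi^v_{j+1}\bigr)-\chi^u_kU^v_K+Y^u_K\chi^v_l\,.
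\]
The $j$th summand on the right depends only on $\nu^{j-1},\nu^j,\nu^{j+1}$. By~\eqref{eq:MZ}
and~\eqref{eq:Ymom}, the right side minus its mean is $\lesssim\sqrt{|K|}$ in $L^q$. As
$\bE(Y^u_iY^v_j)=0$ for $i<j$, the lemma follows.
\end{proof}

\subsection{Step 5. (\textit{Identifying the covariance and the drift})}

The $Y_j$ are uncorrelated. By~\eqref{eq:cob}, their covariance is the asymptotic covariance of $(U_j)$:
\[
  \Sigma_U=\bE(U_0\otimes U_0)+\sum_{j\ge1}\bE(U_0\otimes U_j+U_j\otimes U_0)\,,
\]
where the terms with $j\ge2$ vanish. The same series for the block sums of $(\varphi_k)$ equals
$m\Sigma$. We compare the terms with $j\le n$ by~\eqref{eq:psi} and bound the others by
Lemma~\ref{lem:cov}. This gives $|\Sigma_U-m\Sigma|_\op\ll n^{-8}$. The square root is operator
monotone, so
\[
  \bigl|\Sigma_U^{1/2}-(m\Sigma)^{1/2}\bigr|_\op\le|\Sigma_U-m\Sigma|_\op^{1/2}\ll n^{-4}\,.
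\]
On an extension, write $Z_j=\Sigma_U^{1/2}\zeta_j$ with independent standard cylindrical Gaussian
vectors $\zeta_j$ in $H$. Choose a Brownian motion $W$ with covariance $\Sigma$ and
$W_{(j+1)m}-W_{jm}=(m\Sigma)^{1/2}\zeta_j$. Replacing $Z_j$ by this increment changes $Z^u_j$ by
$\lesssim n^{-4}$ in $L^q$. So the second bound in~\eqref{eq:level1} and Lemma~\ref{lem:double}
hold for the increments of $W$.

Let $\tilde S^{(r)}$ be the iterated sums of $(\psi_k)$. We claim that for $0\le k<l\le n$,
\begin{equation}\label{eq:centred}
  \bigl\|\langle u,\tilde S^{(1)}_{k,l}-W^{(1)}_{k,l}\rangle\bigr\|_q\lesssim1\,,\qquad
  \|V-\bE V\|_q\lesssim\sqrt{l-k}\,,
\end{equation}
where $V=\langle u\otimes v,\tilde S^{(2)}_{k,l}-W^{(2)}_{k,l}\rangle$. Suppose that $m$ divides
$k$ and $l$. The first bound is~\eqref{eq:level1}. In the second, pairs of times in different
blocks are covered by Lemma~\ref{lem:double}. Pairs in the same block give a sum of $1$-dependent
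terms for $\tilde S^{(2)}$, and a sum of independent terms for $W^{(2)}$. Each term is $\lesssim1$
in $L^q$, so~\eqref{eq:MZ} applies to both sums. For general $k$ and $l$, discard the incomplete
blocks at the two ends. As $m\lesssim1$, this changes the simple sums and integrals by $\lesssim1$
and the double ones by $\lesssim\sqrt{l-k}$ in $L^q$. This proves~\eqref{eq:centred}.

By~\eqref{eq:psi}, we may replace $\tilde S$ by $S$ in~\eqref{eq:centred} when $q=p$. Lastly,
$\bE W^{(2)}_{k,l}=(l-k)\Gamma$, and $\bE S^{(2)}_{k,l}=(l-k)\Gamma+O(1)$ by Lemma~\ref{lem:cov}.
Theorem~\ref{thm:coupling} is proved. \qed

\section{Proof of Theorem \ref{thm:iter}}\label{sec:iter}

\subsection{Step 1. (\textit{Independent stretches})}

Let $m_j\ll j^{1/\gamma}$ be the block length in Proposition~\ref{prop:block} for
$N=\lceil2^{4j/\eta}\rceil$. Let $I_j=[2^j+2m_j,2^{j+1})$, which is nonempty for $j\ge j_0$, say.

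\begin{lemma}\label{lem:indep}
One can couple $(\varphi_k)$ with independent vectors $(\tilde\varphi_k)_{k\in I_j}$, $j\ge j_0$,
each distributed as $(\varphi_k)_{k\in I_j}$, so that $\bE|\varphi_k-\tilde\varphi_k|\ll2^{-4j}$
for $k\in I_j$.
\end{lemma}

\begin{proof}
The vectors $(\varphi(y'_k))_{k<2^j}$ and $(\varphi(y'_k))_{k\in I_j}$ are independent. Couple each
of them separately with a copy of the corresponding part of $(\varphi_k)$. This shows that the
joint law of $(\varphi_k)_{k<2^j}$ and $(\varphi_k)_{k\in I_j}$ can be coupled with the product of
its two marginals, with an $L^1$ error $O(2^{-4j})$ in each coordinate.

Apply this for $j=J$, then for $j=J-1$ to the first factor of the product, and so on down to $j_0$.
The total error on $I_j$ is $\ll\sum_{i\ge j}2^{-4i}$, uniformly in $J$. The resulting couplings
live on products of compact balls, and any weak limit point as $J\to\infty$ has the required properties.
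\end{proof}

In particular, $\sum_j2^j\sum_{k\in I_j}|\varphi_k-\tilde\varphi_k|<\infty$ almost surely. So on
subintervals of the $I_j$, the simple and double sums of $(\varphi_k)$ and $(\tilde\varphi_k)$
differ by a bounded amount.

\subsection{Step 2. (\textit{Orders one and two})}

Apply Theorem~\ref{thm:coupling} with $n=2^j$ to $(\tilde\varphi_k)_{k\in I_j}$, independently for
each $j$. This defines the increments of $W$ on $I_j$. In the gaps, including $[0,2^{j_0})$, take
independent Brownian increments. Then $W$ is a Brownian motion with covariance $\Sigma$.

By Markov's inequality, a random variable $V$ satisfies
\begin{equation}\label{eq:Markov}
  \bP\bigl(|V|>\e^A\|V\|_{\log n}\bigr)\le n^{-A}\,.
\end{equation}
For the rest of this section, the constant in $\lesssim$ is random and almost surely finite, and
$0\le k<l\le n$. By BDG and induction on $r$, we have $\|W^{(r)}_{k,l}\|_q\le C_r(q(l-k))^{r/2}$
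for all $q\ge2$. So~\eqref{eq:Markov} with $A=4$ and the Borel-Cantelli lemma give
\begin{equation}\label{eq:Wr}
  |W^{(r)}_{k,l}|\lesssim(l-k)^{r/2}\,.
\end{equation}
Let $R^{(r)}=S^{(r)}-W^{(r)}$. We have to prove that
\begin{equation}\label{eq:Rr}
  |R^{(r)}_{k,l}|\lesssim(l-k)^{(r-1)/2}\,.
\end{equation}
Let $r\in\{1,2\}$. If $[k,l)$ lies in some $I_j$, then~\eqref{eq:Rr} follows from
Theorem~\ref{thm:coupling}, \eqref{eq:Markov} and the Borel-Cantelli lemma. If it lies in a gap,
then $l-k\lesssim1$, and~\eqref{eq:Rr} follows from~\eqref{eq:Wr}. Any $[k,l)$ is a union of
$O(\log n)$ intervals of these two kinds, which settles $r=1$.

Both $S$ and $W$ satisfy Chen's relation: with $S^{(0)}=1$,
\[
  S^{(r)}_{k,l}=\sum_{j=0}^rS^{(j)}_{k,i}\otimes S^{(r-j)}_{i,l}\,,\qquad k\le i\le l\,.
\]
For $W$ this holds because $\mathbf W=\sum_rW^{(r)}$ solves the linear equation
$d\mathbf W=\mathbf W\otimes(dW+\Gamma\,dt)$. So if~\eqref{eq:Rr} is known for the orders below $r$,
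then by~\eqref{eq:Wr},
\begin{equation}\label{eq:Chen}
  \bigl|R^{(r)}_{k,l}-R^{(r)}_{k,i}-R^{(r)}_{i,l}\bigr|\lesssim(l-k)^{(r-1)/2}\,.
\end{equation}
Using~\eqref{eq:Chen} $O(\log n)$ times settles $r=2$.

\subsection{Step 3. (\textit{Higher orders})}

We argue by induction, as in Lyons' extension theorem~\cite{Ly98}. Let $r\ge3$. Bisect $[k,l)$
repeatedly, down to intervals of length one, and apply~\eqref{eq:Chen} at each bisection. There are
$O(\log n)$ generations. Since $(r-1)/2\ge1$, each contributes $\lesssim(l-k)^{(r-1)/2}$ in total.
The intervals of length one contribute $\lesssim l-k$ by~\eqref{eq:Wr}. This proves~\eqref{eq:Rr},
and with it Theorem~\ref{thm:iter}. \qed

\section{Proof of Theorem \ref{thm:hom}}\label{sec:hom}

Let $n=\lceil\eps^{-2}\rceil$. In this section $p>d+1$ is an arbitrary fixed number. Multiplicative
constants may depend on $p$, but the powers of $\log n$ do not. We may assume that $\eps$ is small.

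\subsection{Step 1. (\textit{The Euler scheme and its flow})}

Let $H$ be the Hilbert space of vector fields on $\bR^d$ with the norm
\[
  \|h\|_H^2=\sum_{j=0}^s\int|D^jh(x)|^2(1+|x|)^{-2d}\,dx\,.
\]
It contains $C^s_b$ continuously. By the Sobolev embedding,
\begin{equation}\label{eq:eval}
  |D^jh(x)|\ll(1+|x|)^d\|h\|_H\,,\qquad0\le j\le3\,.
\end{equation}
Let $W$ be given by Theorem~\ref{thm:coupling} for $\varphi(y)=b(\cdot,y)$. Define the random vector fields
\[
  a_k=a(\cdot,y_k)\,,\qquad b_k=b(\cdot,y_k)\,,\qquad w_k=W_{k+1}-W_k\,.
\]
The covariance of $D^jw_k(x)$ is the asymptotic covariance of the observable $D^j_xb(x,\cdot)$.
By Lemma~\ref{lem:cov}, it is bounded uniformly in $x$ for $j\le3$. The same lemma gives $\bar a\in C^3_b$.

Expand $\eps W_{t/\eps^2}=\sum_i\sigma_iB^i_t$, with $\sigma_i\in H$ and independent standard real
Brownian motions $B^i$. Then $\sum_i(|\sigma_i(x)|^2+|D\sigma_i(x)|^2)\ll1$ and
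$\sum_i\sigma_i(x)\otimes\sigma_i(x)=\Sigma(x)$. We realize the diffusion~\eqref{eq:SDE} as the solution of
\[
  d\cX_t=\bar a(\cX_t)\,dt+\sum_i\sigma_i(\cX_t)\,dB^i_t\,.
\]
Its Euler scheme with time step $\eps^2$ is
\[
  u_0=x_0\,,\qquad u_{k+1}=\Phi_k(u_k)\,,\qquad\Phi_k(x)=x+\eps w_k(x)+\eps^2\bar a(x)\,.
\]
The coefficients are bounded and Lipschitz, so the usual BDG and Gronwall estimate gives
$\|\max_{k\le n}|u_k-\cX_{k\eps^2}|\|_p\ll\eps$. By BDG in $L^{\log n}$, the largest oscillation of
$\cX$ over one time step is $\lesssim\eps$ in $L^p$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
  \bigl\|\max_{k\le n}|x_k-u_k|\bigr\|_p\lesssim\eps\,.
\end{equation}

Our coupling is not adapted to the time $k$, so martingale estimates cannot be applied to $x_k-u_k$.
We use the flow of the scheme instead. Let $\Psi_{k,i}=\Phi_{i-1}\circ\cdots\circ\Phi_k$ for $i>k$,
and $\Psi_{k,i}={\rm id}$ for $i\le k$. Let $\cB$ be the closed ball of radius $3\log n$ about $x_0$, and set
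\[
  G_k=\max_{i\le n}\|D\Psi_{k,i}\|_{C^1(\cB)}\ge1\,,\qquad
  G_{k,l}=\max_{i\le n}\|\Psi_{k,i}-\Psi_{l,i}\|_{C^1(\cB)}\,.
\]
We pass from pointwise moment bounds to uniform ones by Minkowski's inequality and the Sobolev inequality
\begin{equation}\label{eq:Sob}
  \sup_\cB|h|\ll\Bigl(\int_\cB\bigl(|h|+|Dh|\bigr)^{d+1}\,dx\Bigr)^{1/(d+1)}\,.
\end{equation}
This costs one derivative and a factor $O(\log n)$.

\begin{lemma}\label{lem:flow}
For $0\le k\le l\le n$, we have $\|G_k\|_p\lesssim1$ and $\|G_{k,l}\|_p\lesssim\eps\sqrt{l-k}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Sob}, it suffices to show that for all $p$, uniformly in $x\in\bR^d$,
\begin{align}
  \bigl\|\max_{i\le n}|D^j\Psi_{k,i}(x)|\bigr\|_p&\ll1\,,&&j=1,2,3\,,\label{eq:flow1}\\
  \bigl\|\max_{i\le n}|D^j\Psi_{k,i}(x)-D^j\Psi_{l,i}(x)|\bigr\|_p&\ll\eps\sqrt{l-k}\,,&&j=0,1,2\,.\label{eq:flow2}
\end{align}
Differentiate $\Psi_{k,i+1}=\Phi_i\circ\Psi_{k,i}$ and use that $w_i$ is centred and independent of
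the earlier fields. The increment of $D^j\Psi_{k,i}(x)$ in $i$ is then $\eps$ times a martingale
difference plus $\eps^2$ times a second term. For $j\ge1$, both are bounded in $L^p$ by a constant
times $\|D^j\Psi_{k,i}(x)\|_p$, plus the norm of a polynomial in the derivatives of orders
$1,\ldots,j-1$. Since $n\eps^2\le2$, Burkholder's inequality, Gronwall's lemma and induction on $j$
give~\eqref{eq:flow1}.

The two terms are thus bounded in $L^p$, as they are for $j=0$. So Burkholder's inequality also
gives the part $i\le l$ of~\eqref{eq:flow2}. For $i>l$, write $\Psi_{k,i}=\Psi_{l,i}\circ\Psi_{k,l}$
and condition on $\Psi_{k,l}$, which is independent of the maps $\Psi_{l,i}$. By the chain rule, the
mean value formula and~\eqref{eq:flow1}, the required bound follows from the one for
$\Psi_{k,l}-{\rm id}$ and its first two derivatives.
\end{proof}

\subsection{Step 2. (\textit{Change of variable})}

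Define the vector fields
\[
  \Delta_k=\sum_{j<k}(b_j-w_j)\,,\qquad
  \rho_k=a_k+Dw_k\,\Delta_k-D\Delta_{k+1}\,b_k-\bar a\,.
\]

\begin{lemma}\label{lem:good}
There is an event $\Omega_n$ of probability $1-O(n^{-2p})$ on which, for all $k\le n$ and all
intervals $K\subset[0,n)$,
\[
  |u_k-x_0|\le\log n\,,\qquad\|\Delta_k\|_{C^2(\cB)}+\|w_k\|_{C^2(\cB)}\lesssim1\,,\qquad
  \|\rho_K\|_{C^1(\cB)}\lesssim\sqrt{|K|}\,.
\]
\end{lemma}

\begin{proof}
The increments of $u_k$ are conditionally Gaussian, with mean and variance $O(\eps^2)$. So the first
bound fails with probability $O(\e^{-c(\log n)^2})$.

For the others, by~\eqref{eq:Markov} and~\eqref{eq:Sob}, it is enough to prove bounds in $L^{\log n}$
at each $x\in\cB$. We need them for the derivatives of $\Delta_k$ and $w_k$ up to order three, and for
those of $\rho_K$ up to order two. By~\eqref{eq:eval}, a partial derivative of order at most three at
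$x\in\cB$ is a linear functional on $H$ of norm $\lesssim1$. So Theorem~\ref{thm:coupling} gives the
bound for $\Delta_k$, and the bound for $w_k$ is a Gaussian moment bound.

Let $K=[k,l)$. Summing the identity $Db_j\,b_i-Dw_j\,w_i=Dw_j(b_i-w_i)+(Db_j-Dw_j)b_i$ over the pairs
$i<j$ in $K$, we find
\begin{multline*}
  \rho_K=\sum_{j\in K}(a_j-\bE a_0)
  +\Bigl\{\sum_{i<j}(Db_j\,b_i-Dw_j\,w_i)-|K|(\bar a-\bE a_0)\Bigr\}\\
  +Dw_K\,\Delta_k-D\Delta_l\,(w_K+\Delta_l-\Delta_k)\,.
\end{multline*}
The last two terms are $\lesssim\sqrt{|K|}$ in the required sense, because $w_K$ is Gaussian. So is
the first sum, by Theorem~\ref{thm:coupling} applied to $a(\cdot,y)-\bE a_0$; here only the law of
that sum matters.

The expression in braces is the image of $S^{(2)}_{k,l}-\sum_{i<j}w_i\otimes w_j-|K|\Gamma$ under
$h\otimes h'\mapsto Dh'\,h$. At $x\in\cB$, each of its partial derivatives up to order two is
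obtained by pairing this tensor with a bounded number of tensors $u\otimes v$ with
$|u|,|v|\lesssim1$. The tensor differs from $S^{(2)}_{k,l}-W^{(2)}_{k,l}$ by the sum of the
independent centred terms $\int_j^{j+1}(W_t-W_j)\otimes dW_t$, $j\in K$. Theorem~\ref{thm:coupling}
and~\eqref{eq:MZ} complete the proof.
\end{proof}

We now work on $\Omega_n$. Call $N\le n$ \emph{admissible} if $|x_k-x_0|\le2\log n$ for all $k<N$,
and fix an admissible $N$. For $k\le N$ put
\[
  z_k=x_k-\eps\Delta_k(x_k)\,.
\]
Then $z_0=x_0$ and $|z_k-x_k|\lesssim\eps$. For small $\eps$, all points at which we use Taylor's
formula below lie in $\cB$. For $k<N$, up to errors $\lesssim\eps^2$,
\begin{align*}
  \Delta_{k+1}(x_{k+1})&=\bigl(\Delta_k+b_k-w_k+\eps D\Delta_{k+1}\,b_k\bigr)(x_k)\,,\\
  w_k(x_k)&=w_k(z_k)+\eps\,(Dw_k\,\Delta_k)(x_k)\,.
\end{align*}
Together with~\eqref{eq:fs}, this gives $z_{k+1}-z_k=\eps w_k(z_k)+\eps^2(\bar a+\rho_k)(x_k)$ up to
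an error $\lesssim\eps^3$. Hence the defects $e_k=z_k-\Phi_{k-1}(z_{k-1})$ satisfy
\begin{equation}\label{eq:defect}
  \bigl|e_k-\eps^2\rho_{k-1}(z_k)\bigr|\lesssim\eps^3\,,\qquad|e_k|\lesssim\eps^2\,,\qquad1\le k\le N\,.
\end{equation}

\subsection{Step 3. (\textit{Summing the defects})}

Since $\Psi_{i,l}(z_i-e_i)=\Psi_{i-1,l}(z_{i-1})$, we have for $k<l\le N$
\begin{equation}\label{eq:tel}
  z_l-\Psi_{k,l}(z_k)=\sum_{i=k+1}^l\bigl(\Psi_{i,l}(z_i)-\Psi_{i,l}(z_i-e_i)\bigr)\,.
\end{equation}
With~\eqref{eq:defect}, this gives the a priori bound
$|z_l-z_k|\lesssim G_{k,l}+\eps^2\sum_{i=k+1}^lG_i$. Define linear maps
$\Lambda_k\colon C^1(\cB)\to\bR^d$ by $\Lambda_kh=D\Psi_{k,N}(z_k)\,h(z_k)$. Then
$|\Lambda_k|_\op\ll G_k$ and
\[
  |\Lambda_l-\Lambda_k|_\op\ll G_l|z_l-z_k|+G_{k,l}
  \lesssim\Xi_{k,l}:=G_l\Bigl(G_{k,l}+\eps^2\sum_{i=k+1}^lG_i\Bigr)\,.
\]
The variables $\Xi_{k,l}$ do not depend on $N$, and $\|\Xi_{k,l}\|_p\lesssim\eps\sqrt{l-k}$ by
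Lemma~\ref{lem:flow}.

Next, take $k=0$ and $l=N$ in~\eqref{eq:tel}. By Taylor's formula and~\eqref{eq:defect},
\begin{equation}\label{eq:main}
  |x_N-u_N|\lesssim\eps+\eps^3\sum_{k=1}^nG_k+\eps^2\Bigl|\sum_{k=1}^N\Lambda_k\rho_{k-1}\Bigr|\,.
\end{equation}
The last sum is a discrete Young integral with the borderline exponents $1/2$ and $1/2$. We estimate
it by the usual dyadic argument, which loses only a logarithm. Let $\ell(i)$ be the largest power of
$2$ dividing $i$. Removing the binary digits of $k$ one at a time, we get
\[
  \Lambda_k=\Lambda_0+\sum_{i\ge1\,:\ i\le k<i+\ell(i)}\bigl(\Lambda_i-\Lambda_{i-\ell(i)}\bigr)\,.
\]
Insert this in~\eqref{eq:main}, sum over $k$ first and apply the bound on $\rho_K$ from
Lemma~\ref{lem:good}. We obtain $|x_N-u_N|\lesssim V$, where
\[
  V=\eps+\eps^3\sum_{k=1}^nG_k+\eps^2\sqrt n\,G_0+\eps^2\sum_{i=1}^n\sqrt{\ell(i)}\;\Xi_{i-\ell(i),i}\,.
\]
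Since $\sum_{i\le n}\ell(i)\ll n\log n$, we have $\|V\|_p\lesssim\eps$ for every $p$.

On $\Omega_n\cap\{V\le\sqrt\eps\}$, each admissible $N$ thus satisfies $|x_N-u_N|\le1$, and so
$|x_N-x_0|\le2\log n$. By induction, all $N\le n$ are admissible on this event, and
$\max_{k\le n}|x_k-u_k|\lesssim V$ there. The complement has probability $O(n^{-2p})$, by
Lemma~\ref{lem:good} and Markov's inequality for a high moment of $V$. On the complement we use the
Cauchy-Schwarz inequality and the trivial bound $\|\max_{k\le n}|x_k-u_k|\|_{2p}\ll\sqrt n$, which
give a contribution $O(n^{-1/2})$. This proves~\eqref{eq:goal} and Theorem~\ref{thm:hom}. \qed

\appendix

\section{Proof of Proposition \ref{prop:block} for maps of type (P)}\label{sec:P}

We show that a polynomially small noise hardly changes the law of an orbit of length $N$, although
it makes the orbit forget its position in $O(\log N)$ steps. The operator $\cL$ below is the standard
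tool of finite time shadowing~\cite{CP92}. Couplings derived from exponential mixing also appear
in~\cite{DKRH}. We may assume that $N$ is large.

Give $X^{N+1}$ the product Riemannian metric, and write $B(z,\delta)$ for its open balls. Let
$\cO\subset X^{N+1}$ be the set of orbit segments of $f$. For maps $f_0,\ldots,f_{N-1}$ of $X$, let
$\cO'$ be the set of sequences with $z_{k+1}=f_k(z_k)$. Choosing $z_0$ according to $\mu$ defines
probability measures $\omega$ on $\cO$ and $\omega'$ on $\cO'$.

\begin{lemma}\label{lem:shadow}
There is $\beta>0$ with the following property. Let $\delta=N^{-\beta-2}$, and let each $f_k$ be
within $O(\delta^2/N)$ of $f$ in $C^1$. For every $z\in\cO$ there is $c(z)>0$ such that, for all
$z'\in(\cO\cup\cO')\cap B(z,\delta)$, both $\omega(B(z',\delta))$ and $\omega'(B(z',\delta))$ equal
$c(z)(1+O(1/N))$.
\end{lemma}

\begin{proof}
Use exponential coordinates $v=(v_0,\ldots,v_N)$ at $z$. Let $\tilde f_k$ be $f_k$ in these
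coordinates, and put $\cH(v)=(v_k-\tilde f_{k-1}(v_{k-1}))_{k=1}^N$. Locally, $\cO'=\{\cH=0\}$. The operator
\[
  \cL v=\bigl(v_k-Df(z_{k-1})v_{k-1}\bigr)_{k=1}^N
\]
has a right inverse of polynomial norm. Indeed, if $h_j=h_j^++h_j^-$ with $h_j^\pm\in E^\pm$, then
$\cL v=h$ is solved by
\[
  v_k=\sum_{j\le k}Df^{k-j}h^-_j-\sum_{j>k}Df^{k-j}h^+_j\,.
\]
Let $P$ be the orthogonal projection on $\cK=\ker\cL$, a space of dimension $\dim X$. Then
$T=(P,\cL)$ is invertible, and we fix $\beta$, independent of $z$ and $N$, with $|T^{-1}|_\op\le N^\beta$.

On the ball $|v|\le4\delta$ define $\Theta(v)=T^{-1}(Pv,\cH(v))$. There we have
$|D\cH-\cL|_\op\ll\delta$, and $|\cH(0)|\ll\delta^2$. Hence
\[
  |D\Theta-I|_\op\ll N^{-2}\,,\qquad|\Theta(v)-v|\ll\delta N^{-2}\,,\qquad\det D\Theta=1+O(1/N)\,.
\]
So $\Theta$ is a diffeomorphism onto its image, which contains the ball of radius $3\delta$.
Moreover, $v\in\cO'$ if and only if $\Theta(v)\in\cK$, and in that case $\Theta(v)=Pv$.

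The map $v\mapsto(v_0,\cH(v))$ is triangular with Jacobian one. In the coordinates $(v_0,\cH)$, the
map $(Pv,\cH(v))$ leaves the second coordinate fixed. Therefore, along $\cO'$, the Jacobian of
$v_0\mapsto Pv$ is $|\det(T\,D\Theta)|=|\det T|(1+O(1/N))$. It follows that $\Theta$ carries
$\omega'$ to a measure on $\cK$ with density $c_1(z)(1+O(1/N))$, where $c_1(z)$ does not depend on the $f_k$.

All this applies also with $f_k=f$. In particular, $z'$ is within $O(\delta N^{-2})$ of $\cK$. The
coordinates distort distances by a factor $1+O(\delta)$. So $\Theta(\cO'\cap B(z',\delta))$ lies
between two balls of $\cK$ with radii $\delta(1\pm O(N^{-2}))$. This gives the estimate for
$\omega'$, and the case $f_k=f$ gives it for $\omega$.
\end{proof}

Pick $z$ according to $\omega$, and then $z'$ according to $\omega'$ conditioned on $B(z,\delta)$.
By Lemma~\ref{lem:shadow}, the density of $z'$ with respect to $\omega'$ is
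\begin{equation}\label{eq:dens}
  \int_{B(z',\delta)}\frac{d\omega(z)}{\omega'(B(z,\delta))}\le1+O(1/N)\,.
\end{equation}
So the law of $z'$ is within $O(1/N)$ of $\omega'$ in total variation. Hence $\omega$ and $\omega'$
have a coupling with expected distance $O(1/N)$. By averaging, the same holds when the maps $f_k$ are
random and independent of the initial point.

We now choose the noise. Embed $X$ isometrically in a Euclidean space, and let $\Pi_y$ be the
orthogonal projection on $T_yX$. Put $J_h(y)=\exp_y(\Pi_yh)$. Let $r=\delta^2/N$, and let $h/r$ have
a fixed smooth radial density with compact support. Then $J_h$ is within $O(r)$ of the identity in
$C^1$. With respect to $\mu$, the point $J_h(y)$ has a density of the form
\[
  K(y,y')=r^{-\dim X}\,\chi\bigl(\dist(y,y')/r\bigr)\,\vartheta(y,y')\,,
\]
where $\chi$ is Lipschitz with compact support and $\vartheta$ is smooth near the diagonal. Thus
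$\|K\|_{\rm Lip}\le N^C$.

Let $\zeta_0$ have law $\mu$, and let $h_j,h'_j$ be independent copies of $h$. For $m\ge2$ set
\[
  \zeta_{j+1}=J_{h'_j}f^mJ_{h_j}(\zeta_j)\,,\qquad y''_{jm}=\zeta_j\,,\qquad
  y''_{jm+i}=f^iJ_{h_j}(\zeta_j)\quad(0<i<m)\,.
\]
The sequence $(y''_k)$ is an orbit of random maps that are $O(r)$-close to $f$ in $C^1$.
By~\eqref{eq:dens}, it can be coupled with $(y_k)$ so that $\bE\dist(y_k,y''_k)\ll1/N$ for $k\le N$.

By exponential mixing, the transition density of the Markov chain $(\zeta_j)$ is
\[
  \int K(\zeta,y)\,K(f^my,\zeta')\,d\mu(y)=\int K(y,\zeta')\,d\mu(y)+O(N^{2C}\e^{-cm})\,.
\]
Choose $m\ll\log N$ so that the error is at most $N^{-2}$. Then $(\zeta_1,\ldots,\zeta_N)$ is within
$1/N$ of an iid sequence in total variation. Given all the $\zeta_j$, the blocks of $(y''_k)$ are
independent, and the law of the $j$th block depends only on $(\zeta_j,\zeta_{j+1})$. So this block can
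be written as $G(\zeta_j,\zeta_{j+1},t_j)$, with a measurable $G$ and independent uniform variables $t_j$.

Replace $(\zeta_j)_{j\ge1}$ by the iid sequence, and discard the block $j=0$ by stationarity of
$(y_k)$. We obtain a two-block factor with error $O(1/N)$ up to time $N-m$. Applying this with a
constant multiple of $N$ in place of $N$ proves the proposition. \qed

\section{Proof of Lemma \ref{lem:sqrt}}\label{sec:sqrt}

We use Minsker's form of the matrix Bernstein inequality; see~\cite[Thm.~7.7.1]{T15}. Let $B_j$ be
independent centred symmetric matrices with $|B_j|_\op\le L$ and $\sum_j\bE B_j^2\le V$, and let
$v=|V|_\op$. Then for $x\ge\sqrt v+L/3$,
\begin{equation}\label{eq:Bern}
  \bP\Bigl(\Bigl|\sum_jB_j\Bigr|_\op\ge x\Bigr)
  \le\frac{8\tr V}{v}\exp\Bigl(-\frac{x^2/2}{v+Lx/3}\Bigr)\,.
\end{equation}

By scaling, let $R=1$. For $\lambda>0$ put
\[
  A'_j=(Q+\lambda)^{-1/2}A_j(Q+\lambda)^{-1/2}\,,\qquad E_\lambda=\sum_j(A'_j-\bE A'_j)\,.
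\]
Then $0\le A'_j\le1/\lambda$, so $|E_\lambda|_\op\le n/\lambda$. Also,
\[
  \sum_j\bE(A'_j-\bE A'_j)^2\le\lambda^{-1}Q(Q+\lambda)^{-1}\,.
\]
Let $\lambda\ge1$. The right side has norm at most $1/\lambda$ and trace at most $n/\lambda$. Raising
its top eigenvalue to $1/\lambda$ gives a matrix $V$ with $v=1/\lambda$ and $\tr V/v\le n+1$.
By~\eqref{eq:Bern}, the part of $E_\lambda$ coming from one residue class has norm above
$t/\sqrt\lambda$ with probability at most $8(n+1)\e^{-t/2}$, for $t\ge2$. Since $q\ge\log n$,
\begin{equation}\label{eq:El}
  \bigl\|\,|E_\lambda|_\op\bigr\|_q\ll q/\sqrt\lambda\,,\qquad\lambda\ge1\,.
\end{equation}

By the integral formula for the square root,
\[
  \hat Q^{1/2}-Q^{1/2}=\frac1\pi\int_0^\infty\sqrt\lambda\,
  \bigl\{(Q+\lambda)^{-1}-(\hat Q+\lambda)^{-1}\bigr\}\,d\lambda\,.
\]
The expression in braces has norm at most $1/\lambda$. It also equals
$(Q+\lambda)^{-1/2}\bigl(I-(I+E_\lambda)^{-1}\bigr)(Q+\lambda)^{-1/2}$, so its norm is at most
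$2|E_\lambda|_\op/\lambda$ when $|E_\lambda|_\op\le1/2$. In all cases it is at most
$\min\{1,2|E_\lambda|_\op\}/\lambda$. By Minkowski's inequality and~\eqref{eq:El},
\[
  \bigl\|\,|\hat Q^{1/2}-Q^{1/2}|_\op\bigr\|_q
  \ll\int_0^1\frac{d\lambda}{\sqrt\lambda}+\int_1^{n^2}\frac{q\,d\lambda}{\lambda}
  +\int_{n^2}^\infty\frac{n\,d\lambda}{\lambda^{3/2}}\ll q^2\,.
\]
All constants are absolute, and the lemma is proved. \qed

\end{document}
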